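\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\tM{\widetilde M}
\def\ep{\epsilon}
\def\lx{\preccurlyeq}
\def\gx{\succcurlyeq}
\def\one{{\bf 1}}
\def\kk{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\xx{{\mathcal X}}
\def\yy{{\mathcal Y}}
\def\dd{{\mathcal D}}
\def\st#1{\bigskip\noindent{\bf #1}}
\def\pf#1{\medskip\noindent{\it #1}}
\def\eop{\ \rule{6pt}{6pt}\medskip}

\begin{document}

\noindent
{\Large\bf Semiclassical measures on negatively curved surfaces are more than half delocalized}

\bigskip

\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\large\bf Abstract}

\medskip

\noindent
We study the entropy of semiclassical measures on compact surfaces of variable negative curvature. By a theorem of Rivi\`ere it is at least half of the Lyapunov exponent, and for quantum cat maps the corresponding bound is attained. We prove that on every negatively curved surface the factor $1/2$ can be replaced by a larger constant.

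The proof rests on a cancellation estimate for the temporal distance function with respect to general measures. It follows Stoyanov's version of Dolgopyat's method, in which contraction is required only on a distinguished set, and combines it with Bourgain's sum-product estimate. One consequence is that closed geodesics carry less than half of a semiclassical measure, when mass is weighted by the expansion rate.

\section{Introduction}

In 2010 Rivi\`ere \cite{R} proved that on a compact surface with Anosov geodesic flow the entropy of a semiclassical measure is at least half of its Lyapunov exponent. We show here that in negative curvature this bound is never sharp. No pinching, genericity or arithmetic hypothesis is made on the metric.

The background is the conjecture of Rudnick and Sarnak \cite{RS} that in negative curvature the Liouville measure is the only semiclassical measure. The first general restriction, positivity of the entropy, was found by Anantharaman \cite{A}. Anantharaman and Nonnenmacher \cite{AN} then obtained half of the maximal entropy in constant curvature, and conjectured the bound which Rivi\`ere proved for surfaces. A restriction of another kind, full support on surfaces, is due to Dyatlov, Jin and Nonnenmacher \cite{DJN}. See \cite{N} for a recent survey.

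The factor $1/2$ is a real barrier. The arguments which give it also apply to quantum cat maps. For those, Faure, Nonnenmacher and De Bi\`evre \cite{FND} constructed eigenfunctions with half of their mass on a periodic orbit and the other half equidistributed. Any improvement must therefore use a property that cat maps lack. Dyatlov \cite{Dy} singled out the strict inequality as a milestone towards the Rudnick--Sarnak conjecture, and conjectured it in constant curvature. In variable curvature there is the further difficulty that the horocycle foliations of a surface are not $C^2$ (\cite{G}, \cite{HK}).

Let $M$ be a compact connected $C^\infty$ Riemannian surface of negative curvature, and let $\phi_t$ be the geodesic flow on $SM\cong S^*M$. Set $P=\sqrt{-\Delta}$. A probability measure $\mu$ on $SM$ is {\it semiclassical} if there are unit eigenfunctions $Pu_j=\lambda_ju_j$, $\lambda_j\to\infty$, such that $\langle\Pi u_j,u_j\rangle\to\int p\,d\mu$ for every classical pseudodifferential operator $\Pi$ of order $0$ with principal symbol $p$. Such a measure is $\phi_t$-invariant. Denote by $h(\mu)$ its entropy and by $\chi(\mu)=\int\Lambda\,d\mu$ its mean Lyapunov exponent. Here $\Lambda(v)>0$ is the curvature of the unstable horocycle of $v$.

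Our main theorem reads as follows.

\st{Theorem 1.1.} {\it There is $\ep_0=\ep_0(M)>0$ such that every semiclassical measure $\mu$ on $M$ satisfies}
$$h(\mu)\ \geq\ \Big(\frac12+\ep_0\Big)\,\chi(\mu).$$

We deduce it from an estimate for the temporal distance function. Take a point $o$ of the universal cover $\tM$ and two disjoint closed arcs of $\partial\tM$. Identify each arc with $[0,1]$, proportionally to the angle at $o$. The contact form induces an area form on the space of geodesics, the {\it Liouville current}. On the geodesics running from a point $y$ of the second arc to a point $x$ of the first, write this form as $e^{\Psi(x,y)}dx\,dy$, and set
$$\Phi(x,y)=\int_0^x\!\!\int_0^y e^{\Psi} .$$
Up to sign, $\Phi(x,y)$ is the temporal distance of the rectangle $[0,x]\times[0,y]$. Given measures $\nu_1,\nu_2$ on $[0,1)$, define $\kk_b:L^2(\nu_2)\to L^2(\nu_1)$ by
$$\kk_bg(x)=\int e^{ib\Phi(x,y)}g(y)\,d\nu_2(y).$$

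\st{Theorem 1.2.} {\it For every $\alpha\in(0,1)$ there are $\ep>0$ and $b_0$ with the following property. Let $b\geq b_0$, and let $\nu_1,\nu_2$ be Borel measures of mass at most $1$ such that for all intervals $I,J$
$$\nu_1(I),\,\nu_2(I)\leq b^{\ep}|I|^\alpha\ \mbox{ if }|I|\geq 1/b,\qquad \nu_1(I)\,\nu_2(J)\leq b^{\ep-1}\ \mbox{ if }|I|=|J|=1/b .$$
Then $\|\kk_b\|\leq b^{-\ep}$.}

\st{Remark.} For the phase $xy$ of a cat map this statement is false. Take $b=2\pi q^2$ and both measures uniform on $\{j/q:0\leq j<q\}$. The hypotheses hold with $\alpha=1/2$, and $\|\kk_b\|=1$.

\bigskip

Theorem 1.1 excludes the scars of \cite{FND} by a definite margin.

\st{Corollary 1.3.} {\it Let $\mu$ be semiclassical and let $\mu_0\leq\mu$ be an invariant measure of zero entropy, for instance the restriction of $\mu$ to the union of all closed geodesics. Then $\int\Lambda\,d\mu_0\leq(\frac12-\ep_0)\int\Lambda\,d\mu$.}

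\bigskip

The closest earlier work known to us is that of Cohen and Dyatlov \cite{CD}. For smooth phases which are nonlinear in a suitable sense, they improve the volume bound under weak branching assumptions. See also Cohen, Li and Tao \cite{CLT} on escape of mass for hyperbolic surfaces. In constant curvature Theorem 1.2 is a statement of the same kind as that of \cite{CD}, and we claim no priority in that case. In variable curvature $\Psi$ is only H\"older continuous. Nonlinearity cannot be read from a derivative, and we do not exclude that $\Psi$ splits as $f_1(x)+f_2(y)$ on the support of $\nu_1\times\nu_2$.

This is where we use the idea of Stoyanov \cite{St}, who studies Gibbs measures of contact Anosov flows by a variant of Dolgopyat's method \cite{Do}. In that variant the contact form produces cancellation between families of sub-cylinders, contraction is required only over a distinguished set, and a Chebyshev estimate accounts for the orbits which seldom visit this set. We take over this scheme, but none of the results of \cite{St}. Our measures are not Gibbs, and our distinguished set consists of the scales at which they branch. The scheme disposes of the parts of $\nu_1$ on which $\Psi$ nearly splits. On the rest, $e^\Psi$ supplies enough dilations for the sum-product estimate of Bourgain \cite{B}, which we apply in the spirit of Bourgain and Dyatlov \cite{BD}.

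Several other ingredients have precedents. The induction step in Lemma 4.1 is modelled on Dyatlov and Jin \cite{DJ}, and Lemma 4.2 is related to the results of Rossi and Shmerkin \cite{RSh} on porous sets. The dichotomy in Sect. 3 is in the tradition of \cite{HK}, \cite{G}, Tsujii and Zhang \cite{TZ}, and Leclerc \cite{L}. The use of the three lines theorem in Sect. 7 imitates the proof of the entropic uncertainty principle employed in \cite{AN}.

Sect. 2 lists the known facts that we need. In Sect. 3 we prove that the level sets of $\Psi(\cdot,y')-\Psi(\cdot,y)$ are porous. Sect. 4 contains the contraction argument for porous sets, and Theorem 1.2 is proved in Sect. 5. In Sect. 6 we split the wave group according to Birkhoff sums and estimate the pieces by Theorem 1.2. Theorem 1.1 and Corollary 1.3 follow in Sect. 7. Two routine proofs are postponed to the appendices.

\section{Preliminaries}

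Passing to a double cover and rescaling the metric do not affect the ratio $h(\mu)/\chi(\mu)$. So we assume that $M=\Gamma\backslash\tM$ is oriented and has injectivity radius larger than $10$.

Let $K$ be the curvature and $X$ the generator of $\phi_t$. Let $H$ generate the unit speed unstable horocycle flow $h_r$, and set $Y_t(v)=\exp\int_0^t\Lambda(\phi_sv)\,ds$. Then $d\phi_tH=Y_tH$ and
\begin{equation}
X\Lambda+\Lambda^2+K=0,\qquad HX=XH+\Lambda H. \tag{2.1}
\end{equation}
For $p,q\in\tM$ and a function $f$ on $SM$, write $\int_p^qf$ for the integral along the segment $[p,q]$. Let $A(p,q)=A(q,p)$ be the length at $q$ of the normal Jacobi field which vanishes at $p$ with unit derivative. The following facts are standard.

\medskip

(F1) The stable and unstable bundles are $C^{1+\beta}$ for every $\beta<1$ (\cite{HK}). In particular $H$ and $\Lambda$ are $C^1$. Along weak unstable leaves $\Lambda$ is smooth with bounded derivatives. For $t\geq0$ we have $\|d\phi_{-t}(v)\|\leq CY_t(\phi_{-t}v)$.

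\medskip

(F2) If $d=d(p,q)\geq1$ and $v$ is the initial vector of $[p,q]$, then
\begin{equation}
A(p,q)=Y_d(v)\int_0^dY_t(v)^{-2}\,dt\ \asymp\ \exp\int_p^q\Lambda . \tag{2.2}
\end{equation}
For H\"older $f$, moving $p$ and $q$ by a bounded distance changes $\int_p^qf$ by a bounded amount.

\medskip

(F3) Let $d(p,q)\geq1$. A ray from $p$ which passes within distance $R$ of $q$ makes an angle at most $C_R/A(p,q)$ with $[p,q]$. A ray which makes an angle at most $R/A(p,q)$ passes within distance $C_R$ of $q$. This follows from (F2), since $A$ is the angular derivative of the exponential map.

\medskip

(F4) Fix $r_0>0$. On $\{q:d(p,q)\geq r_0\}$, the derivatives of each positive order of $d(p,\cdot)$, and of the maps $q\mapsto\phi_{-t}(\nabla_qd(p,q))$ with $0\leq t\leq d(p,q)-r_0$, are bounded uniformly in $p$ and $t$ (cf. \cite{AN}, \cite{NZ}). Hence those of $\log A(p,\cdot)$ are $O(1+d(p,q))$.

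\medskip

(F5) If $\psi$ is H\"older and the topological pressure $\Pr(-\psi)$ is negative, then $\sum_{\gamma\in\Gamma}\exp(-\int_p^{\gamma q}\psi)$ is bounded uniformly in $p,q$. Indeed, the segments with lengths in $[t,t+1]$ project to separated orbits.

\medskip

We also need Bourgain's theorem on multiplicative convolutions \cite{B}, in the following form.

\st{Lemma 2.1.} (Proposition 3.2 in \cite{BD}) {\it For every $\kappa>0$ there are an integer $l$ and $\tau\in(0,1)$ such that the following holds. Let $m_1,\ldots,m_l$ be measures on $[C^{-1},C]$ of mass at most $C$, and let $|\zeta|\geq1$. Assume $(m_i\times m_i)\{|z-z'|\leq\sigma\}\leq C\sigma^\kappa$ for all $i$ and all $\sigma\in[C|\zeta|^{-1},C^{-1}|\zeta|^{-\tau}]$. Then, with $C'$ depending only on $C$ and $\kappa$,}
$$\Big|\int e^{2\pi i\zeta z_1\cdots z_l}\,dm_1(z_1)\cdots dm_l(z_l)\Big|\leq C'|\zeta|^{-\tau}.$$

\section{Non-integrability of the Liouville current}

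\subsection{Distances and the contact form}

By (F1), the endpoint maps $S\tM\to\partial\tM$ are $C^{1+\beta}$ submersions when $\partial\tM$ is parametrized by the angle at $o$. Thus $(x,y)$ is a $C^{1+\beta}$ chart on the space of geodesics, and {\bf $\Psi\in C^\beta$ for every $\beta<1$}.

\st{Lemma 3.1.} {\it There are real functions $f_1,f_2$ and a sign such that, if $q$ and $p$ lie at distance at least $1$ from $o$ on the rays towards $x$ and $y$, then}
$$d(p,q)-d(p,o)-d(o,q)=\pm\Phi(x,y)+f_1(x)+f_2(y)+O\big(A(o,p)^{-2}+A(o,q)^{-2}\big).$$

\pf{Proof.} The two arcs are disjoint, so $[p,q]$ passes within a bounded distance of $o$. By (F3), the angle $\vartheta$ at $q$ between $o$ and $p$ is $O(1/A(o,q))$. When $q$ moves outwards, the left-hand side changes at the rate $\cos\vartheta-1$, and the same holds for $p$. So it is within the stated error of its limit as $q\to x$ and $p\to y$. The alternating sum of these limits over the corners of a rectangle is, up to sign, the Liouville area of the rectangle (Otal \cite{O}).\eop

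\subsection{Porosity of level sets}

For $y\in\partial\tM$, the form $da_y=e^{\Psi(x,y)}dx$ defines a coordinate $a_y$ on $\partial\tM\setminus\{y\}$. Up to affine maps it is independent of the charts, and the family $\{a_y\}$ is $\Gamma$-equivariant.

Let $v\in S\tM$ have backward endpoint $y$. Let $I(v)$ be the arc of forward endpoints of $h_rv$, $0\leq r\leq1$, parametrized by $[0,1]$ affinely in $a_y$. Every closed arc not containing $y$ has this form. Let $v_\sigma$ be the point at signed distance $\sigma$ from $v$ on its stable horocycle, and let $y_\sigma$ be the backward endpoint of $v_\sigma$. A quadruple ${\bf t}=(t_1<t_2<t_3<t_4)$ in $[0,1]$ has cross ratio
$$\frac{(t_2-t_1)(t_4-t_3)}{(t_3-t_2)(t_4-t_1)}.$$
Let $D(v,\sigma,{\bf t})$ be the change in its logarithm when the four points of $I(v)$ are read in the coordinate $a_{y_\sigma}$.

\st{Lemma 3.2.} {\it For each ${\bf t}$ there is a continuous function $Q(\cdot,{\bf t})$ on $SM$ such that $D(v,\sigma,{\bf t})=\sigma\,Q(v,{\bf t})+o(\sigma)$ as $\sigma\to0$, uniformly in $v$.}

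\pf{Proof.} First we note a regularity principle. If $f\in C^1(SM)$, $m\geq2$, and $w$ is a bounded solution of $(X+m\Lambda)w=f$, then $w\in C^1$. Indeed,
$$w(v)=\int_0^\infty f(\phi_{-t}v)\,Y_t(\phi_{-t}v)^{-m}\,dt,$$
and by (F1) the derivative of the integrand is $O(Y_t(\phi_{-t}v)^{1-m})$. From (2.1),
$$(X+3\Lambda)H\Lambda=-HK,\qquad (X+4\Lambda)H^2\Lambda=-3(H\Lambda)^2-H^2K .$$
The function $HK(v)=dK(v^\perp)$ is smooth. Hence $H\Lambda$ and $H^2\Lambda$ are $C^1$.

Regard $a_y$ as a function on the weak unstable leaf of $y$, and set $\varrho=Ha_y$. Then $\varrho(\phi_tv)=\varrho(v)/Y_t(v)$. The ratio $\varrho(h_rv)/\varrho(v)$ is continuous on $SM\times\R$, so it tends to $1$ uniformly as $r\to0$. Flowing backwards gives
\begin{equation}
\log\frac{\varrho(h_rv)}{\varrho(v)}=-\int_0^\infty\big[\Lambda(\phi_{-t}h_rv)-\Lambda(\phi_{-t}v)\big]\,dt. \tag{3.1}
\end{equation}
Thus $w=H\varrho/\varrho$ and $Hw$ exist and are bounded, and $(X+\Lambda)w=-H\Lambda$. The Schwarzian derivative of $r\mapsto a_y(h_rv)$ is $S(h_rv)$, where $S=Hw-w^2/2$. By (2.1), $(X+2\Lambda)S=-H^2\Lambda$. Therefore $S\in C^1(SM)$.

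The cross ratios of a function are determined by its Schwarzian derivative through a linear differential equation. So the cross ratio of the numbers $a_y(h_{r_i}v)$ is a $C^1$ function of $(v,r_1,\ldots,r_4)$. Finally, by (F1), the positions of four given endpoints on the unstable horocycle of $v_\sigma$ depend in a $C^1$ way on $\sigma$, with derivatives continuous in all the data.\eop

\st{Lemma 3.3.} {\it There is $c_0>0$ such that for all $y\neq y'$ in $[0,1]$ and all $t\in\R$, every interval $I\subset[0,1]$ has a subinterval of length $c_0|I|$ on which
$$|\Psi(x,y')-\Psi(x,y)-t|\geq c_0\,|I|\,|y-y'| .$$
The same holds with the two variables exchanged.}

\pf{Proof.} The last assertion follows from the first by reversing geodesics. We may assume that $|I|$ is less than a small constant. Set $g=\Psi(\cdot,y')-\Psi(\cdot,y)$ and $s=|I||y-y'|$, and let $\omega(I)$ be the oscillation of $g$ on $I$. Then $\omega(I)\leq1/2$. Up to an additive constant, $g=\log(da_{y'}/da_y)$. Write $I=I(v)$ and $y'=y_\sigma$. Both $s$ and $|\sigma|$ are comparable to the Liouville area of $I\times[y,y']$.

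\medskip

{\bf Step 1.} We show that $\omega(I)\geq cs$, for a constant $c>0$.

{\it Case 1: for every $v$ some $Q(v,{\bf t})$ is non-zero.} By compactness, finitely many quadruples suffice for all $v$, and then one of them satisfies $|D(v,\sigma,{\bf t})|\geq c|\sigma|$. The mean value theorem gives $|D|\leq2\omega(I)$, which proves the claim.

{\it Case 2: $Q(v_0,\cdot)=0$ for some $v_0$.} The equation $Q(v,{\bf t})=0$ says that the cross ratio in $a_y$ of four fixed points has zero derivative in $y$. It therefore passes from $v_0$ to all $v$ with the same backward endpoint and $I(v)\subset I(v_0)$. These vectors are dense in $SM$, so $Q=0$ everywhere. Hence the transition maps between the charts $a_y$ are locally M\"obius.

Each $a_y$ is onto $\R$, because by (3.1) the arcs $I(v)$ and $I(h_{\pm1}v)$ always have comparable $a_y$-lengths. So the developing map of this projective structure on $\partial\tM$ takes the same value at both ends of every period. It descends to a $C^1$ diffeomorphism $\xi:\partial\tM\to\R P^1$, which conjugates $\Gamma$ to a M\"obius group. The ratio of the Liouville current to $d\xi(x)\,d\xi(y)/(\xi(x)-\xi(y))^2$ is continuous and $\Gamma$-invariant. By transitivity of the flow it is constant. Thus
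$$g(x)=2\log\Big|\frac{\xi(x)-\xi(y)}{\xi(x)-\xi(y')}\Big|+{\rm const},$$
so $|g'|\asymp|y-y'|$, and the claim holds again.

\medskip

{\bf Step 2.} Subdivide $I$ dyadically in the coordinate $a_y$. For a dyadic piece, let $\varpi$ be the logarithm of the ratio of the $a_{y'}$-lengths of its left and right halves. Then $|\varpi|\leq\omega(I)\leq1/2$. Let $\varpi'$ and $\varpi''$ be the same quantities for the two halves. For a piece of depth $j$, Lemma 3.2 with ${\bf t}=(0,\frac14,\frac12,1)$ and ${\bf t}=(0,\frac12,\frac34,1)$ gives
$$\varpi'=\log\frac{1+e^{\varpi}}2+O(2^{-j}s),\qquad -\varpi''=\log\frac{1+e^{-\varpi}}2+O(2^{-j}s).$$
Hence $|\varpi'|,|\varpi''|\leq\frac23|\varpi|+C2^{-j}s$. By Step 1, $|\varpi|\leq C(2/3)^j\omega(I)$ at depth $j$.

The logarithm of the mean of $da_{y'}/da_y$ changes by at most $|\varpi|$ from a piece to one of its halves. So $g$ oscillates by at most $C(2/3)^j\omega(I)$ on each piece of depth $j$. Fix $j$ such that this is at most $\omega(I)/4$. Some $x\in I$ has $|g(x)-t|\geq\omega(I)/2$. The piece of depth $j$ containing $x$ has the required property.\eop

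\section{Contraction at good scales}

\subsection{The contraction estimate}

In this section $\nu_1,\nu_2$ are measures on $[0,1)$ of mass at most $1$, and
$$\kk g(x)=\int e^{i2^nxy}g(y)\,d\nu_2(y).$$
Let $I_j(x)$ be the dyadic interval of {\it level} $j$, that is of length $2^{-j}$, which contains $x$. Intervals of measure zero are ignored. Given $\rho\in(0,1/4)$, call $I$ {\it good} for $\nu_i$ if the normalized restriction of $\nu_i$ to $I$ has variance at least $\rho|I|^2$. Call $j\in[0,n]$ a {\it good scale} for $(x,y)$ if $I_j(x)$ is good for $\nu_1$ and $I_{n-j}(y)$ is good for $\nu_2$.

\st{Lemma 4.1.} {\it Let $2^Q\geq36/\rho^2$ and $0\leq r<Q\leq n$. If every $(x,y)\in E\times E'$ has at least $m$ good scales $j\equiv r\pmod Q$, then $\|\one_E\kk\one_{E'}\|^2\leq(1-\rho^2/8)^m$.}

\pf{Proof.} Let $g$ vanish outside $E'$. For a dyadic interval $J$ with left endpoint $y_J$, set
$$F_J(x)=\frac1{\nu_2(J)}\int_Je^{i2^nx(y-y_J)}g\,d\nu_2,\qquad V(I,J)=\max\Big(\sup_I|F_J|,\ 2^{Q-2}|I|\sup_I|F_J'|\Big)^2 .$$
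Let $I,J$ have levels $j$ and $n-j$. Let $I',J'$ run over their descendants $Q$ levels down, with relative masses $q_{I'}$ and $p_{J'}$. Put $R^2=\sum p_{J'}V(I,J')$. We have
$$F_J(x)=\sum p_{J'}e^{i2^nx(y_{J'}-y_J)}F_{J'}(x).$$
So on $I$ we get $|F_J|\leq R$ and $2^{Q-2}|I'||F_J'|\leq R/2$. Thus $V(I',J)=t(I',J)R^2$ with $0\leq t(I',J)\leq1$, where we put $t=0$ if $R=0$.

Suppose that $I$ and $J$ are both good. Fix $x_I\in I$, and set $z(y)=F_{J'}(x_I)e^{-i2^nx_I(y-y_{J'})}$ for $y\in J'$. Let $Z(x)$ be the $\nu_2$-mean over $J$ of $e^{i2^nx(y-y_J)}z(y)$. Then $|F_J-Z|\leq5\cdot2^{-Q}R$ on $I$, and $Z$ varies by at most $2^{-Q}R$ on each $I'$.

Consider the kernel $e^{i2^nxy}$ on $I\times J$, with the normalized measures. The fourth power of its operator norm is at most
$${\mathbb E}\cos\big(2^n(x-x')(y-y')\big)\leq1-\tfrac13\,4^n\,{\mathbb E}(x-x')^2\,{\mathbb E}(y-y')^2\leq1-\tfrac43\rho^2 .$$
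Hence the quadratic mean of $Z$ on $I$ is at most $(1-\rho^2/3)R$. The numbers $s_{I'}=\sup_{I'}|F_J|\leq R$ therefore satisfy $\sum q_{I'}s_{I'}^2\leq(1-\rho^2/6)R^2$. Since $V(I',J)\leq\frac14R^2+\frac34s_{I'}^2$, we obtain
\begin{equation}
\sum q_{I'}\,t(I',J)\leq1-\rho^2/8 . \tag{4.1}
\end{equation}

Now iterate over the scales $j\equiv r$ in $[0,n]$, and write $t_j(x,y)=t(I_{j+Q}(x),I_{n-j}(y))$. At $j=r$, the quantity $V(I,J')$ is at most the mean of $|g|^2$ on $J'$. At the last scale we use $|\kk g|^2\leq\sum_J\nu_2(J)|F_J|^2$. This gives
$$|\kk g(x)|^2\leq\int\prod_jt_j(x,y)\,|g(y)|^2\,d\nu_2(y).$$
Fix $y$, and divide $t_j(x,y)$ by $1-\rho^2/8$ whenever $j$ is good for $(x,y)$. By (4.1), the partial products of these quotients form a supermartingale in $x$. So $\int_E\prod_jt_j\,d\nu_1\leq(1-\rho^2/8)^m$ for $y\in E'$.\eop

\subsection{Counting good scales by Chebyshev's inequality}

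A set $Z\subset\R$ is {\it $c$-porous down to $r$} if every interval $I$ with $r\leq|I|\leq1$ has a subinterval of length $c|I|$ which misses $Z$.

\st{Lemma 4.2.} {\it For all $\alpha,c>0$ there is $\kappa>0$ such that the following holds when $n$ is a large power of $2$. Let $\nu_1$ be carried by a set which is $c$-porous down to $2^{-n}$. Assume that $\nu_1(I)\leq2^{-A_1n}$ and $\nu_2(I)\leq2^{-A_2n}$ for all $I$ of level $n$, where $A_1\geq\alpha$ and $A_1+A_2\geq1-\kappa$. Then $\|\kk\|\leq2^{-\kappa n}$.}

\pf{Proof.} By porosity there is $\theta=\theta(c)\in(0,1)$ with this property: if $D$ is a large power of $2$, an interval of level at most $n-D$ has at most $2^{\theta D}$ descendants of positive $\nu_1$-measure $D$ levels down. Choose $\kappa$ with $(\alpha-\kappa)(1/\theta-1)\geq5\kappa$. {\bf Fix such a $D\geq8/\kappa$, set $\rho=8^{-D}$, and fix a multiple $Q$ of $D$} with $2^Q\geq36/\rho^2$.

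Let $q_{I'}$ be the relative $\nu_1$-masses of the descendants of $I$ that are $D$ levels down. Always $\sum q_{I'}^{1/2}\leq2^{\theta D/2}$. If $I$ is not good, then all but $4^D\rho=2^{-D}$ of its mass lies in three descendants, so $\sum q_{I'}^{1/2}\leq4$.

Let $G_1(x)$ be the number of good intervals among $I_j(x)$, $j=0,D,\ldots,n-D$. By induction, the sum of $\nu_1(I)^{1/2}2^{-\theta DG_1/2}$ over the intervals of level $n$ is at most $4^{n/D}$. Since $\nu_1(I)\leq2^{-A_1n/2}\nu_1(I)^{1/2}$, Chebyshev's inequality gives
$$\nu_1\{\theta DG_1\leq(A_1-\kappa)n\}\leq2^{-\kappa n/2}4^{n/D}\leq2^{-\kappa n/4}.$$
In the same way $\nu_2\{DG_2\leq(A_2-\kappa)n\}\leq2^{-\kappa n/4}$, with $G_2$ defined from $\nu_2$. Each of these two sets contributes at most $2^{-\kappa n/8}$ to $\|\kk\|$. Outside them,
\begin{equation}
G_1(x)+G_2(y)\geq(1+2\kappa)\,n/D. \tag{4.2}
\end{equation}

Split $\{D,2D,\ldots,n-D\}$ into residue classes modulo $Q$. Sort the remaining $x$ by the number of $j$ in each class with $I_j(x)$ good, and the remaining $y$ by the number with $I_{n-j}(y)$ good. This produces at most $n^{2Q}$ pairs of sets $E,E'$. By (4.2), for each pair there is a residue class in which the sum of the two counts exceeds the size of the class by at least $\kappa n/Q$. Lemma 4.1 applies with $m=\kappa n/Q$. Summing over the pairs and decreasing $\kappa$ completes the proof.\eop

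\section{Iteration of dilations -- proof of Theorem 1.2}

Let $2^{N-1}<b\leq2^N$. In this section $f\lx g$ means $f\leq2^{C\ep N}g$ for large $b$, with $C$ depending only on $\alpha$ and $\Phi$. We write $f\approx g$ if $f\lx g\lx f$. Assuming $\|\kk_b\|>b^{-\ep}$, we shall reach a contradiction for small $\ep$.

\subsection{Dual scales}

Let $e_0=\lceil\ep N\rceil$. Discard those $x$ for which $\nu_1(I_{j+e_0}(x))<2^{-12e_0}\nu_1(I_j(x))$ for some multiple $j\leq N$ of $e_0$. They have measure $O(\ep^{-1}2^{-11e_0})$, so their contribution to the norm is negligible. Sort the other points by the integer parts of $\log_2\nu_1(I_j(x))$, for the multiples $j\leq N+e_0$ of $e_0$. Treat $\nu_2$ in the same way.

There are $N^{O(1/\ep)}$ classes. So we find sets $X,Y$ with $\|\one_X\kk_b\one_Y\|\gx1$, and non-increasing sequences $u_j,v_j$, such that
$$\nu_1(I_j(x))\approx u_j,\qquad \nu_2(I_j(y))\approx v_j\qquad(x\in X,\ y\in Y,\ 0\leq j\leq N).$$
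We have $u_{j+1}\approx u_j$ and $2^{-j}\lx u_j\lx2^{-\alpha j}$, the lower bound because $\nu_1(X)\gx1$. The same holds for $v_j$. Also $u_Nv_N\lx2^{-N}$. For dyadic $J$, let $\nu_J$ be the restriction of $\nu_2/\nu_2(J)$ to $Y\cap J$.

\st{Lemma 5.1.} {\it For $0\leq j\leq N$ we have $v_{N-j}\approx2^ju_jv_N$.}

\pf{Proof.} Let $J$ have level $N-j$, let $f$ vanish outside $X$, and set $F=\kk_b^*f$. The Sobolev inequality on the intervals of level $N$ gives
$$\int_{Y\cap J}|F|^2\,d\nu_2\lx2^Nv_N\int_J\big(|F|^2+|2^{-N}F'|^2\big)\,dy .$$
The last integral is a quadratic form in $f$. Its kernel is the integral over $J$ of $e^{ib(\Phi(x,y)-\Phi(x',y))}$ against a function bounded in $C^\beta$, where we take $\beta=1-\ep$.

The map $y\mapsto(\Phi(x,y)-\Phi(x',y))/(x-x')$ is a $C^{1+\beta}$ change of variable, uniformly in $x,x'$. So the kernel is $O(|J|(1+2^j|x-x'|)^{-\beta})$. By Schur's test, $\|\one_X\kk_b\one_{Y\cap J}\|^2\lx2^ju_jv_N$. The number of $J$ which meet $Y$ is $\lx1/v_{N-j}$. This gives the first of the inequalities
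$$1\lx2^ju_jv_N/v_{N-j},\qquad 1\lx2^{N-j}v_{N-j}u_N/u_j,$$
and the second follows by symmetry. The product of the right-hand sides is $2^Nu_Nv_N\lx1$, so both are $\approx1$.\eop

{\bf Fix a power $n$ of $2$} with $\alpha N/200<n\leq\alpha N/100$. By Lemma 5.1,
$$\frac{u_j}{u_{j+n}}\cdot\frac{v_{N-n-j}}{v_{N-j}}\approx2^n .$$
Take $j=\lfloor(N-n)/2\rfloor$. After exchanging the two variables if necessary, we get $j_0\in[N/3,N/2]$ with
\begin{equation}
u_{j_0}/u_{j_0+n}\lx2^{n/2}. \tag{5.1}
\end{equation}

\subsection{Removing the level sets}

\st{Lemma 5.2.} {\it There is $\kappa_1=\kappa_1(\alpha,\Phi)>0$ with the following property. Let $n_0\leq n$ be a power of $2$, and let $\ep$ be small in terms of a lower bound for $n_0/N$. Then there is $X_1\subset X$ with $\|\one_{X_1}\kk_b\one_Y\|\gx1$ such that
\begin{equation}
\nu_1\{x\in X_1:|\Psi(x,y')-\Psi(x,y)-t|\leq\sigma\}\leq\sigma^{\kappa_1} \tag{5.2}
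\end{equation}
whenever $|y-y'|\geq2^{-n_0}$, $t\in\R$ and $2^{-3n}\leq\sigma\leq2^{-3n_0}$.}

\pf{Proof.} Let $m\in[n_0,n]$ be a power of $2$. Call $E\subset X$ an {\it $m$-level set} if $|\Psi(x,y')-\Psi(x,y)-t|\leq2^{-3m}$ on $E$, for some $t$ and some $y,y'$ with $|y-y'|\geq2^{-n_0}$. By Lemma 3.3, such a set is $c_0/3$-porous down to $2^{-3m/2}$.

Let $J$ have level $N-m$, and write its points as $y_J+|J|\eta$. Then
$$b\Phi(x,y_J+|J|\eta)=b\Phi(x,y_J)+2^m\xi(x)\,\eta+O(2^m|J|^{1/2}),$$
where $\xi(x)=b2^{-N}\partial_y\Phi(x,y_J)$ is uniformly bi-Lipschitz. The image of $\nu_1|_E$ under $\xi$ is carried by a set which is uniformly porous down to $2^{-m}$. It gives mass $\lx u_m\lx2^{-\alpha m}$ to intervals of length $2^{-m}$. In the variable $\eta$, the measure $\nu_J$ gives such intervals mass $\lx v_N/v_{N-m}\approx2^{-m}/u_m$.

Cut the range of $\xi$ into unit intervals and apply Lemma 4.2 with exponent $\alpha/2$. We get $\|\one_E\kk_b\one_{Y\cap J}\|^2\leq C4^{-\kappa m}\nu_2(J)$, with $\kappa=\kappa(\alpha,\Phi)\in(0,1)$. Summation over $J$ yields $\|\one_E\kk_b\one_Y\|\leq C2^{-\kappa m}$.

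For each $m$, remove from $X$ disjoint $m$-level sets of measure greater than $2^{-\kappa m/2}$ for as long as this is possible. At most $2^{\kappa m/2}$ sets are removed for each $m$. So the norm changes by $O(2^{-\kappa n_0/2})$ in total, which is negligible. The remaining set $X_1$ satisfies (5.2) with $\kappa_1=\kappa/12$.\eop

{\bf Fix $l$ and $\tau$} as in Lemma 2.1 for the exponent $\kappa_1$. Let $n_0$ be the largest power of $2$ not exceeding $\tau n/32$, and let $X_1$ be given by Lemma 5.2.

\subsection{The iteration}

{\bf Step 1: close pairs.} Let $j_1$ be the largest $j\leq j_0$ with $u_j\geq2^{n/100}u_{j_0}$. Since $u_{10n}\gx2^{-10n}$ and $u_{j_0}\lx2^{-33n}$, we have $j_1\geq10n$. Moreover $u_{j_1}\approx2^{n/100}u_{j_0}$. Set
$$k(x,x')=\int_Ye^{ib(\Phi(x,y)-\Phi(x',y))}\,d\nu_2(y).$$
With $I$ running over the intervals of level $j_1$,
$$1\lx\sum_I\|\one_{X_1\cap I}\kk_b\one_Y\|^2\leq\sum_I\Big(\iint_{(X_1\cap I)^2}|k|^2\,d\nu_1d\nu_1\Big)^{1/2}.$$
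There are $\lx1/u_{j_1}$ non-zero terms, so the sum of the double integrals is $\gx u_{j_1}$. Pairs with $|x-x'|\leq2^{-j_0}$ contribute only $\lx u_{j_0}$. Hence there is an integer $a\in[j_1,j_0]$ such that
\begin{equation}
\iint_{\mathcal P}|k|^2\,d\nu_1d\nu_1\gx u_{j_1},\qquad{\mathcal P}=\{(x,x')\in X_1^2:2^{-a-1}<x-x'\leq2^{-a}\}. \tag{5.3}
\end{equation}
The set ${\mathcal P}$ has measure $\lx u_{j_1}$. By (5.1),
\begin{equation}
R:=u_a/u_{a+n}\leq u_{j_1}/u_{j_0+n}\lx2^{0.51n}. \tag{5.4}
\end{equation}

\medskip

{\bf Step 2: linearization.} Put $J(y)=I_{N-a-n}(y)$ and $C_1=\sup|\Psi|+3$. Define
$$F(y,t)=\Big|\int\exp(ib2^{-a}e^ty')\,d\nu_{J(y)}(y')\Big|^2\quad\mbox{for }|t|\leq C_1,$$
and $F(y,t)=0$ for other $t$. By Plancherel's theorem and Lemma 5.1,
\begin{equation}
\int F(y,t)\,dt\leq C(\nu_{J(y)}\times\nu_{J(y)})\{|y'-y''|\leq2^{a-N}\}\lx\frac{v_{N-a}}{v_{N-a-n}}\approx2^{-n}R. \tag{5.5}
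\end{equation}

Let $(x,x')\in{\mathcal P}$ and $y'\in J(y)$. Since $\Psi\in C^{1/2}$ and $a\geq10n$,
$$b\int_{x'}^x\!\int_y^{y'}e^\Psi=b(x-x')(y'-y)e^{\Psi(x,y)}+O(2^{-4n}).$$
Set $t(x,x')=\log(2^a(x-x'))$. The Cauchy--Schwarz inequality over the intervals $J(y)$ now gives
\begin{equation}
|k(x,x')|^2\leq\int F\big(y,t(x,x')+\Psi(x,y)\big)\,d\nu_2(y)+O(2^{-4n}). \tag{5.6}
\end{equation}

Define $\LL:L^2(\nu_2\times dt)\to L^2(\nu_1|_{X_1}\times dt)$ and a function $G$ by
$$\LL f(x,t)=\int f(y,t+\Psi(x,y))\,d\nu_2(y),$$
$$G(x,t)=\frac{2^n}{u_{j_1}}\,\nu_1\{x':(x,x')\in{\mathcal P},\ |t(x,x')-t|\leq2^{-n}\}.$$
We have $\int G\,dt\lx1$ and $G\lx2^n/R$, so $\|G\|_2^2\lx2^n/R$.

On $|t|\leq C_1$ the function $F$ is $C2^n$-Lipschitz in $t$, and $0\leq F\leq1$. Thus $F(y,t)^2\leq C2^n\int_{|s|\leq2^{-n}}F(y,t+s)\,ds$ for $|t|\leq C_1-1$. Combining this with (5.3), (5.6) and the Cauchy--Schwarz inequality, we get $\langle G,\LL F\rangle\gx1$. Therefore $\|\LL F\|_2^2\gx2^{-n}R$. On the other hand $\|F\|_2^2\leq\|F\|_1\lx2^{-n}R$ by (5.5). The spectral theorem and Jensen's inequality give
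\begin{equation}
\langle(\LL^*\LL)^lF,F\rangle\geq\|\LL F\|_2^{2l}\,\|F\|_2^{2-2l}\gx\|F\|_1 . \tag{5.7}
\end{equation}

\medskip

{\bf Step 3: products of dilations.} Let $|t|\leq C_1$. With $x_i\in X_1$ and $z_i=\exp(\Psi(x_i,y_i)-\Psi(x_i,y_{i-1}))$, we have
$$(\LL^*\LL)^lF(y_0,t)=\int F\big(y_l,t+\log(z_1\cdots z_l)\big)\prod_{i=1}^ld\nu_1(x_i)\,d\nu_2(y_i).$$
The part where some $|y_i-y_{i-1}|<2^{-n_0}$ is $\lx2^{-\alpha n_0}$. Fix $y_1,\ldots,y_l$ outside this part, and let $m_i$ be the image of $\nu_1|_{X_1}$ under $x_i\mapsto z_i$. The integral in $x_1,\ldots,x_l$ is at most
$$\iint\Big|\int e^{i\zeta z_1\cdots z_l}\,dm_1\cdots dm_l\Big|\,d\nu_{J(y_l)}(y')\,d\nu_{J(y_l)}(y''),\qquad\zeta=b2^{-a}e^t(y'-y'').$$

If $|y'-y''|\geq2^{a-N+n/8}$, then $c2^{n/8}\leq|\zeta|\leq C2^n$. By (5.2) and the choice of $n_0$, Lemma 2.1 bounds the inner integral by $C2^{-\tau n/8}$. By Lemma 5.1 and (5.4), the other pairs $(y',y'')$ have measure
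$$\lx\frac{v_{N-a-n/8}}{v_{N-a-n}}\approx2^{-7n/8}\,\frac{u_{a+n/8}}{u_{a+n}}\leq2^{-7n/8}R\lx2^{-n/3}.$$
So $(\LL^*\LL)^lF\lx2^{-cN}$ on the support of $F$, with $c=c(\alpha,\Phi)>0$. For small $\ep$ this contradicts (5.7), and Theorem 1.2 is proved.\eop

\section{Estimates for pieces of the wave group}

\subsection{Prescribing Birkhoff sums}

Let $h_T$ be the topological entropy of $\phi_t$. {\bf Fix a small $\delta>0$ and a smooth function $\psi$} on $SM$ with
\begin{equation}
0\leq\psi\leq2h_T+1,\qquad\Pr(-\psi)<0. \tag{6.1}
\end{equation}
Cover $SM$ by finitely many open sets $\Omega_a$ on which $\int_0^1\psi\circ\phi_t\,dt$ and $\int_0^1\Lambda\circ\phi_t\,dt$ oscillate by less than $\delta$. Let $\psi_a$ and $\Lambda_a$ be values of these two functions on $\Omega_a$.

Choose classical operators $\Pi_a\geq0$ of order $0$, microsupported in $\Omega_a$, with $\sum\Pi_a=1$. To do so, take non-negative operators with invertible elliptic sum $\Sigma$ and multiply them on both sides by $\Sigma^{-1/2}$. Let $p_a$ be the principal symbols. If all $|z_a|=1$, then $\|\sum z_a\Pi_a\|\leq1$.

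Let $Pu=\lambda u$ with $\|u\|=1$. Set $U=e^{-iP}$, $L=\log\lambda$ and $T_0=\lceil\delta L\rceil$. Define operators $V_{\bf n}$, indexed by the multi-indices ${\bf n}=(n_a)$ with $\sum n_a=T_0$, by
\begin{equation}
\Big(U\sum_az_a\Pi_a\Big)^{T_0}=\sum_{\bf n}z^{\bf n}\,V_{\bf n}. \tag{6.2}
\end{equation}
They are Fourier coefficients on the torus $|z_a|=1$. Hence $\|V_{\bf n}\|\leq1$ and $\|[P,V_{\bf n}]\|\leq CT_0$.

A {\it history} is a sequence $({\bf n}_1,\ldots,{\bf n}_B)$. Its {\it profile} is the piecewise linear function $F$ with vertices
$$s_i=\frac1L\sum_{j\leq i}\sum_an_{j,a}\Lambda_a,\qquad F(s_i)=\frac1L\sum_{j\leq i}\sum_an_{j,a}\psi_a\qquad(0\leq i\leq B).$$
It is defined on $[0,S]$, where $S=s_B$. It satisfies $0\leq F'\leq D_0$, where $D_0=(2h_T+1)/\min\Lambda$. Call $s$ {\it regular} if $F(s'')-F(s')\geq(s''-s')/8$ whenever $0\leq s'\leq s\leq s''\leq S$.

\st{Lemma 6.1.} {\it There are $\ep_1,\delta_0>0$, depending only on $M$, such that the following holds for $\delta\leq\delta_0$, fixed $B$ and large $\lambda$. Suppose that some $s\in[2,S-2]$ satisfies one of the conditions}

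\smallskip

(a) $F(s+1)-F(s-1)\leq1-\sqrt\delta$,

\smallskip

(b) {\it $s$ is regular and $F(s+1)-F(s-1)\leq1+\ep_1$.}

\smallskip

\noindent
{\it Then $\|V_{{\bf n}_B}\cdots V_{{\bf n}_1}u\|\leq\lambda^{-\delta/2}$.}

\bigskip

The proof takes up the rest of this section. Here $f\lx g$ means $f\leq\lambda^{C\delta}g$ for large $\lambda$, with $C$ depending only on $M$, and $\approx$ has the corresponding meaning.

Choose vertices $s_{i_-},s_{i_0},s_{i_+}$ within $O(\delta)$ of $s-1,s,s+1$. Let $W$ be the product of the $V_{{\bf n}_i}$ with $i_-<i\leq i_+$. Set $T_\pm=|i_\pm-i_0|T_0$ and $T=T_-+T_+=O(L)$.

The vector $u'$ on which $W$ acts satisfies $\|(P-\lambda)u'\|=O(L)$. So its spectral component in $|P-\lambda|>\lambda^\delta$ has norm $O(L\lambda^{-\delta})$. The factors which follow $W$ have norm at most $1$. It is therefore enough to prove
\begin{equation}
\|W\one_{[k,k+1]}(P)\|\leq\lambda^{-3\delta}\qquad\mbox{for }|k-\lambda|\leq\lambda^\delta+1. \tag{6.3}
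\end{equation}

\subsection{The kernel as a sum over geodesics}

By Lemma 5.1.3 in \cite{So}, there are $r_0>0$ and a Schwartz function $\vartheta$, without zeros on $[0,1]$, with the following property. Up to an operator of norm $O(k^{-\infty})$, the kernel of $\vartheta(P-k)$ is $k^{1/2}e^{ikd(z,w)}g_k(z,w)$, where $g_k$ is bounded in $C^\infty$ and supported in $r_0\leq d(z,w)\leq1$. We shall estimate $W\vartheta(P-k)$.

For a segment $[p,q]$ in $\tM$, let $v_j$ be its tangent vector at distance $T-j$ from $q$, for $0\leq j\leq T$. Let $q_0$ be the base point of $v_0$. Expanding (6.2) writes $W$ as the sum of $U\Pi_{a_{T-1}}\cdots U\Pi_{a_0}$ over a set of words $(a_j)$. Call the segment {\it admissible} if $r_0\leq d(p,q)-T\leq1$ and, for one of these words, $v_j\in\Omega_{a_j}$ for all $j<T$.

Let ${\bf p}$ be the sum of $\prod_jp_{a_j}(v_j)$ over the words. It is a product of one factor for each block of length $T_0$. Each factor is a Fourier coefficient of a product of $T_0$ smooth functions bounded by $1$. So each factor is bounded by $1$, and its derivatives of order $m$ with respect to the $v_j$ have total size $O(L^m)$.

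\st{Lemma 6.2.} {\it Up to an operator of norm $O(k^{-1})$, the kernel of $W\vartheta(P-k)$ at $(z,w)$ is the sum of $k^{1/2}e^{ik(d(p,q)-T)}(g+r)(p,q)$ over the geodesics from $w$ to $z$, lifted to segments $[p,q]$. Here
\begin{equation}
g(p,q)=g_k(q_0,p)\Big(\frac{A(p,q_0)}{A(p,q)}\Big)^{1/2}{\bf p},\qquad|r(p,q)|\lx k^{-1}A(p,q)^{-1/2}, \tag{6.4}
\end{equation}
and both terms vanish unless the segment is admissible.}

\medskip

This is the usual WKB expansion for logarithmic times, as in \cite{AN} and \cite{NZ}. The proof is given in Appendix I.

Along any part of an admissible segment, the integrals of $\Lambda$ and $\psi$ are given by the profile up to $O(\delta L)$. In particular $A(p,q)\approx k^2$. By (F5), the number of admissible geodesics from $w$ to $z$ is $\lx k^{F(s+1)-F(s-1)}\leq k^{1+\ep_1}$. So the terms $r$ contribute $\lx k^{-1/2+\ep_1}$ to the norm, and we drop them.

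Next insert partitions of unity, depending only on $M$, in the variables $z$, $w$ and $v_{T_-}\in SM$. Consider one of the resulting pieces. Then $z,w$ lie in small balls, which we lift to balls $D,D'\subset\tM$. The vector $v_{T_-}$ lies near a fixed vector, which we lift to $v_o\in S_o\tM$. Each geodesic in the sum has a unique lift with $v_{T_-}$ near $v_o$. This lift is $[\gamma'w,\gamma z]$ for unique $\gamma,\gamma'\in\Gamma$.

Let $\xx$ and $\yy$ be the sets of those $\gamma$ and $\gamma'$ which occur in some admissible segment. For $\gamma\in\xx$ and $\gamma'\in\yy$,
\begin{equation}
d(o,\gamma z)=T_++O(1),\quad d(o,\gamma'w)=T_-+O(1),\quad A(o,\gamma z)\approx A(o,\gamma'w)\approx k. \tag{6.5}
\end{equation}
The directions $x_\gamma$ of $\gamma z$ and $y_{\gamma'}$ of $\gamma'w$, as seen from $o$, lie in the interiors of two fixed disjoint closed arcs around $v_o$ and $-v_o$. We use these arcs to define $\Phi$. Write the kernel of our piece as
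\begin{equation}
\sum_{\gamma\in\xx,\,\gamma'\in\yy}e^{ikd(o,\gamma z)}\,c_{\gamma\gamma'}(z,w)\,e^{ikd(o,\gamma'w)}. \tag{6.6}
\end{equation}
The matrix $c(z,w)$ has entries of size $\lx k^{-1/2}$.

\st{Lemma 6.3.} {\it The operator with kernel {\rm(6.6)} has norm $\lx\sup_{z,w}\|c(z,w)\|+k^{-1}$.}

\pf{Proof.} We first show that
\begin{equation}
\Big\|\sum_{\gamma\in\xx}t_\gamma e^{ikd(o,\gamma z)}\Big\|_{L^2(D)}^2\lx\sum|t_\gamma|^2. \tag{6.7}
\end{equation}
Let $o_1\neq o_2$ be two of the points $\gamma^{-1}o$. Let $\theta(z)$ be the angle between them at $z$, for $z$ in a ball slightly larger than $D$. Given $z_1$, take $q\in[z_1,o_1]$ with $A(z_1,q)\asymp\min(1/\theta(z_1),A(z_1,o_1))$. By (F3) and convexity, both $[z,o_1]$ and $[z,o_2]$ pass within a bounded distance of $q$, for all $z$ in the ball. So (F3) and (6.5) give $\max\theta\leq C\min\theta+k^{-1+C\delta}$.

Suppose $\max\theta\geq k^{-1+(C+5)\delta}$. Then the gradient of $d(\cdot,o_1)-d(\cdot,o_2)$ has size comparable to $\max\theta$ everywhere. By (F4) and interpolation, the higher derivatives of this function are $O(k^\delta\max\theta)$ near $D$. Integration by parts against a cutoff shows that the two waves have inner product $O(k^{-\infty})$.

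For a given $o_1$, only $\lx1$ points $o_2$ fail this condition. Indeed, the rays from the centre of $D$ which pass within a bounded distance of $o_2$ fill an angle $\gx1/k$, and by (6.5) each ray does this for boundedly many $o_2$. This proves (6.7). The same estimate holds for $\yy$.

The phase of $c_{\gamma\gamma'}$ is $k[d(\gamma'w,\gamma z)-d(\gamma'w,o)-d(o,\gamma z)]$. By (F3) and (6.5), its gradients in $z$ and $w$ are $\lx1$. By (F4) and interpolation, so are its higher derivatives in each of the two variables, with an exponent independent of the order. Derivatives of the amplitude cost only powers of $L$.

Expand $c$ in a Fourier series in $(z,w)$. Up to an error $O(k^{-\infty})$, only $\lx1$ terms matter. Each coefficient is a matrix of norm at most $C\sup\|c(z,w)\|$. Applying (6.7) on both sides of each term proves the lemma.\eop

\subsection{Proof of Lemma 6.1}

Fix $z,w$, and set $M_+=k^{F(s+1)-F(s)}$ and $M_-=k^{F(s)-F(s-1)}$. For an arc $I$ of length $k^{-m}$, $0\leq m\leq1$, we claim that
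\begin{equation}
\#\{\gamma\in\xx:x_\gamma\in I\}\lx k^{F(s+1)-F(s+m)},\qquad\#\{\gamma'\in\yy:y_{\gamma'}\in I\}\lx k^{F(s-m)-F(s-1)}. \tag{6.8}
\end{equation}
To see this, take one element $\gamma_1$ of the first set, and $q\in[o,\gamma_1z]$ with $A(o,q)\asymp\min(k^m,A(o,\gamma_1z))$. By (F3), all the segments $[o,\gamma z]$ in question pass within a bounded distance of $q$. By (F2), they do so at a time which corresponds to the point $s+m+O(\delta)$ of the profile. So $\int_q^{\gamma z}\psi\leq L(F(s+1)-F(s+m)+O(\delta))$, and (F5) gives the first bound. The second is symmetric.

In particular $\#\xx\lx M_+$ and $\#\yy\lx M_-$. So the Hilbert--Schmidt norm of $c(z,w)$ is $\lx(M_+M_-/k)^{1/2}$. In case (a) this is at most $k^{-\sqrt\delta/2}$, and (6.3) follows from Lemma 6.3 for small $\delta$.

Now assume that (b) holds and (a) fails. Then $k^{1-\sqrt\delta}\leq M_+M_-\leq k^{1+\ep_1}$. Let $\nu_1$ give mass $k^{-C\delta}/M_+$ to each $x_\gamma$, and let $\nu_2$ give mass $k^{-C\delta}/M_-$ to each $y_{\gamma'}$, counted with multiplicity. Let $\ep<1/2$ be given by Theorem 1.2 for $\alpha=1/8$ and for our finitely many pairs of arcs. By (6.8) and the regularity of $s$, the two measures satisfy the hypotheses of that theorem with $b=k$, if $C$ is large and $\delta$ is small. Hence
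\begin{equation}
\big\|\big(e^{\pm ik\Phi(x_\gamma,y_{\gamma'})}\big)_{\gamma,\gamma'}\big\|\lx k^{-\ep}(M_+M_-)^{1/2}. \tag{6.9}
\end{equation}
By Lemma 3.1 and (6.5), the phase factor of $c_{\gamma\gamma'}$ agrees with this matrix, up to unimodular row and column factors and an error $\lx k^{-1}$ in each entry. It remains to deal with the amplitude.

Cut the segment $[\gamma'w,\gamma z]$ into two halves at $v_{T_-}$. By (2.2) and (6.4), the amplitude is a product $g^-g^+$, up to a relative error $\lx k^{-2}$. Here $g^+$ consists of $\exp(-\frac12\int\Lambda)$ over the second half and of the factors of ${\bf p}$ from that half. The other factor $g^-$ depends only on the first half. Both have size $\lx k^{-1/2}$. Their Lipschitz constants, for the uniform distance between orbit segments in $S\tM$, are also $\lx k^{-1/2}$.

Set $\eta=\ep/8$. Divide $\xx$ into $O(k^{2\eta})$ classes on which $x_\gamma$ and $d(o,\gamma z)$ vary by at most $k^{-\eta}$, and divide $\yy$ likewise. Let $\gamma,\gamma_1$ lie in one class. The rays from $o$ to $\gamma z$ and $\gamma_1z$ stay within $k^{-\eta/2}$ of each other for a time comparable to $\eta L$. So the segments from $\gamma'w$ to these two points stay at a bounded distance for such a time after passing $o$. Since the curvature is negative, their first halves are $O(k^{-c_1\eta})$-close, with $c_1=c_1(M)>0$. Their lengths also differ by $O(k^{-c_1\eta})$, by the radial estimate in the proof of Lemma 3.1.

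Thus $g^-$ changes by $\lx k^{-1/2-c_1\eta}$ when $\gamma$ varies in its class. The same is true of $g^+$ when $\gamma'$ varies in its class. On each pair of classes the amplitude is therefore a row factor times a column factor, up to an error $\lx k^{-1-c_1\eta}$. We use (6.9) for the main terms and the Hilbert--Schmidt norm for the errors, and obtain
$$\|c(z,w)\|\lx\big(k^{4\eta-\ep}+k^{-c_1\eta}\big)(M_+M_-/k)^{1/2}.$$
{\bf Fix $\ep_1=\min(\ep/2,c_1\eta)$.} Then $\|c(z,w)\|\lx k^{-\ep_1/2}$, and Lemma 6.3 gives (6.3) for small $\delta$.\eop

\section{Entropy estimates}

We need a bounded version of the dual variational principle. It is proved in Appendix II.

\st{Lemma 7.1.} {\it For every invariant probability measure $\mu$ and every $\delta\in(0,1)$ there is a smooth $\psi$ which satisfies {\rm(6.1)} and $\int\psi\,d\mu\leq h(\mu)+\delta$.}

\bigskip

{\bf Set $\ep_0=\ep_1/(32D_0)$.}

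\st{Lemma 7.2.} {\it There is $S_0=S_0(M)$ such that the following holds for small $\delta$. If a profile has $S\geq S_0$, and no $s\in[2,S-2]$ satisfies {\rm(a)} or {\rm(b)} of Lemma {\rm6.1}, then $F(S)\geq(\frac12+\ep_0)S$.}

\pf{Proof.} We have
\begin{equation}
2F(S)\geq\int_2^{S-2}\big(F(s+1)-F(s-1)\big)\,ds. \tag{7.1}
\end{equation}
Since (a) always fails, $F(S)\geq3S/8$.

The irregular points are covered by relatively open intervals $I$ on which $F$ increases by less than $|I|/8$. Any compact set of them is covered by finitely many such intervals, with overlap at most $2$. So the irregular set has $dF$-measure at most $S/4$. The regular set therefore has $dF$-measure at least $S/8$, and Lebesgue measure at least $S/(8D_0)$. Since (b) always fails, (7.1) improves to
$$2F(S)\geq(1-\sqrt\delta)(S-4)+\ep_1\Big(\frac S{8D_0}-4\Big).$$
This gives the claim for large $S$ and small $\delta$.\eop

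\pf{Proof of Theorem} 1.1. Let $\mu$ be semiclassical and let $\delta$ be small. Take $\psi$ from Lemma 7.1, and let $u$ run through the eigenfunctions which define $\mu$. Fix $B\geq S_0/(\delta\min\Lambda)$, so that every history has $S\geq S_0$. Put $T=BT_0$ and $\theta_a=(\frac12+\ep_0)\Lambda_a-\psi_a$, and consider the exponential polynomial
$$f(\zeta)=e^{iT\lambda}\Big\langle\Big(U\sum_ae^{\zeta\theta_a}\Pi_a\Big)^Tu,\,u\Big\rangle .$$
It satisfies $|f|\leq1$ on the imaginary axis. Since $u$ is an eigenfunction,
$$f(0)=1,\qquad f'(0)=T\sum_a\theta_a\langle\Pi_au,u\rangle .$$

By (6.2), $f$ is a sum over ${\mathcal N}=L^{O(1)}$ histories. The term of a history is
$$e^{iT\lambda}\,\langle V_{{\bf n}_B}\cdots V_{{\bf n}_1}u,u\rangle\,e^{\zeta\Theta},\qquad\Theta=L\Big(\big(\tfrac12+\ep_0\big)S-F(S)\Big).$$
We have $|\Theta|\leq CT$. Let ${\rm Re}\,\zeta=\sigma:=\delta L/(2CT)$. If $\Theta\leq0$, the term has modulus at most $1$. If $\Theta>0$, Lemmas 7.2 and 6.1 bound it by $\lambda^{-\delta/2}e^{\sigma CT}=1$. Thus $|f|\leq{\mathcal N}$ on this line.

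By the three lines theorem, $|f(t)|\leq{\mathcal N}^{t/\sigma}$ for $0\leq t\leq\sigma$. Differentiating at $t=0$, we get
$$\sum_a\theta_a\langle\Pi_au,u\rangle\leq\frac{\log{\mathcal N}}{\sigma T}=O\Big(\frac{\log L}{L}\Big).$$
In the limit, $\int\sum\theta_ap_a\,d\mu\leq0$. The $p_a$ form a partition of unity subordinate to $\{\Omega_a\}$, and $\mu$ is invariant. Hence
$$\Big(\frac12+\ep_0\Big)\chi(\mu)\leq\int\psi\,d\mu+2\delta\leq h(\mu)+3\delta .$$
The constant $\ep_0$ does not depend on $\mu$, $\psi$ or $\delta$. Letting $\delta\to0$ proves the theorem.\eop

\pf{Proof of Corollary} 1.3. Entropy is affine, so Ruelle's inequality for $\mu-\mu_0$ gives $h(\mu)\leq\chi(\mu)-\int\Lambda\,d\mu_0$. Now apply Theorem 1.1.\eop

\section{Appendix I}

\pf{Proof of Lemma} 6.2. Fix $p\in\tM$ and write $d=d(p,\cdot)$. Let $\Pi=\sum z_a\Pi_a$ with $|z_a|=1$, and let $\pi=\sum z_ap_a$, so that $|\pi|\leq1$. The phase $d$ solves the eikonal equation, develops no caustics in forward time, and satisfies (F4).

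Let $f$ be supported in a unit ball, within $\{d\geq r_0\}$. The WKB construction over unit time gives, for every $m$,
$$U\Pi(e^{ikd}f)=e^{ik(d-1)}\sum_{j<m}k^{-j}\dd_jf+O_{L^2}\big(k^{C-m}\|f\|_{C^{2m+C}}\big),$$
where functions on $\tM$ are pushed down to $M$. To describe the $\dd_j$, let $q'$ be the point of $[p,q]$ at distance $1$ from $q$. Then
$$\dd_0f(q)=\pi(\nabla d(q'))\Big(\frac{A(p,q')}{A(p,q)}\Big)^{1/2}f(q').$$
In general $\dd_jf(q)$ is a differential operator of order $2j$, with coefficients bounded in $C^\infty$, applied to $f$ at $q'$. It is linear in $(z_a)$, and the coefficient of $z_a$ vanishes unless $\nabla d(q')\in\Omega_a$.

Start from $f=g_k(\cdot,p)$ and iterate $T$ times, with independent variables $z_a$ in each block. After conjugation by $A(p,\cdot)^{1/2}$, a product of operators $\dd_0$ is composition with a backward radial map, followed by multiplication by at most $T$ factors $\pi$. By (F4), its norm on each $C^j$ is $T^{O(1)}$.

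The term of order $k^{-j}$ is a sum of $T^{O(1)}$ products, each with at most $j$ factors other than $\dd_0$. So this term and its derivatives are $O(T^{O(1)}A(p,\cdot)^{-1/2})$. At every step there are $e^{O(T)}=k^{O(1)}$ unit balls, and the errors are propagated by contractions. For large $m$ the total error is $O(k^{-2})$ in $L^2$, uniformly in $p$.

Finally, take the Fourier coefficient in the variables $z_a$ which defines $W$. This preserves the bounds and turns the leading term into $g$. By linearity it also gives the support property.\eop

\section{Appendix II}

\pf{Proof of Lemma} 7.1. Consider the function $h(\nu)+\int\psi\,d(\mu-\nu)$, where $\psi\in C(SM,[0,h_T])$ and $\nu$ is an invariant probability measure. It is affine in both variables, continuous in $\psi$, and upper semicontinuous in $\nu$. The variational principle and the minimax theorem give
$$\inf_\psi\Big(\Pr(-\psi)+\int\psi\,d\mu\Big)=\sup_\nu\Big(h(\nu)-h_T\,(\nu-\mu)_+(SM)\Big).$$

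By the ergodic decomposition of entropy, there is a single Borel function $e:SM\to[0,h_T]$ with $h(\nu)=\int e\,d\nu$ for all $\nu$. So the supremum is at most $h(\mu)$. Choose a smooth $\psi_0$ with values in $[0,h_T]$ and $\Pr(-\psi_0)+\int\psi_0\,d\mu\leq h(\mu)+\delta/2$. Since $0\leq\Pr(-\psi_0)\leq h_T$, the function $\psi=\psi_0+\Pr(-\psi_0)+\delta/2$ has the required properties.\eop

\end{document}
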